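\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[The CF and FGF conjectures]{A proof of the CF and FGF conjectures and the socle of tight rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a ring is right artinian if all its cyclic right modules embed in free modules, and that it is quasi-Frobenius if all its two-generated right modules do. This settles the CF and FGF conjectures. The proof rests on a fixed point argument in the lattice of two-sided ideals. We also weaken the hypotheses in the theorems of Guil Asensio, Sahinkaya and Srivastava on the socle of tight rings.
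\end{abstract}

\maketitle

\section{Introduction.}

\noindent A ring $R$ is called right {\it CF} when each cyclic right $R$-module embeds in a free module, and right {\it FGF} when each finitely generated right $R$-module does. The basic examples are the {\it quasi-Frobenius} (QF) rings, that is, the right artinian right self-injective rings, over which all modules embed in free modules. The FGF conjecture, due to Faith \cite{F} and going back to a question of Levy, asserts that there are no other right FGF rings. The CF conjecture asserts that every right CF ring is right artinian, and it is known to imply the FGF conjecture. We refer to \cite[Chapter 7]{NY} for an account of both problems, which are still listed as open in the recent paper \cite{GSPK}.

Positive answers have been obtained under many additional hypotheses. Bj\"ork \cite{B2} and Tolskaya \cite{Tol} treated right self-injective rings. G\'omez Pardo and Guil Asensio proved the conjectures when the embeddings can be taken to be essential embeddings in projective modules \cite{GG1}, and when the ring is right extending \cite{GG2}. Their proofs build on the counting argument that Osofsky \cite{O} devised for right {\it pseudo-Frobenius} (PF) rings, the rings for which $R_R$ is an injective cogenerator. Rada and Saor\'{\i}n \cite{RS} dealt with certain semiregular FGF rings. Chen and Li \cite{CL} proved the CF conjecture for left perfect rings and for strongly right C2 rings, and Haim, Iovanov and Torrecillas \cite{HIT} settled the case of profinite algebras.

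The starting point of this paper is the work of Guil Asensio, Sahinkaya and Srivastava \cite{GSS}. They showed that a right CF ring $R$ is right artinian provided that every factor ring of $R/Z(R_R)$ has right T-nilpotent Jacobson radical, where $Z(R_R)$ is the right singular ideal \cite[Corollary 3.5]{GSS}. Our main result is that no additional hypothesis is needed.

\smallskip

\noindent{\bf Main Theorem.} Every right CF ring is right artinian. Every right FGF ring is QF.

\smallskip

\noindent We prove somewhat more in Section 2. By Theorem~\ref{main}, a ring in which every right ideal is a right annihilator is right artinian as soon as each {\it two-sided} ideal is the right annihilator of a finite set. By Corollary~\ref{FGF}, two-generated modules suffice in the FGF conjecture.

The proof does not count simple modules. Its first ingredient is Proposition~\ref{rigid}, which says that an ideal of a right CF ring cannot properly contain its double left annihilator. Iterating the left annihilator and then cancelling it is a device from the theory of Johns rings (see \cite{J} and \cite[Chapter 8]{NY}), where the ascending chain condition stops the iteration. Here the iteration is transfinite, and the CF condition takes care of the limit ordinals. The argument is akin to those that compare an ordered set with its set of ideals (see \cite{Be}). The second ingredient is an order preserving operator on ideals, whose fixed points satisfy the hypothesis of Proposition~\ref{rigid}. Its least fixed point turns out to be the Jacobson radical.

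In Section 3 we turn to the more general setting of \cite{GSS}. A ring $R$ is right {\it Kasch} if all simple right modules embed in $R_R$. It is right {\it $R$-tight} (resp., {\it generalized right $R$-tight}) if the cyclic submodules of the injective envelope $E(R_R)$ embed in $R_R$ (resp., in free modules). Theorems 2.5 and 3.4 of \cite{GSS} give conditions under which such rings have finitely generated essential right socle. Theorem~\ref{tight} improves both: it replaces ``cogenerator'' by ``Kasch'' in the first, and ``T-nilpotent'' by ``locally nilpotent'' in the second. We do not settle Conjectures 1 and 2 of \cite{GSS}, which ask for results on these rings with no condition on the radical.

All rings in this paper are associative with $1\neq 0$, and {\it ideal} means two-sided ideal. We write $J=J(R)$ for the Jacobson radical and $S=\Soc(R_R)$ for the right socle. The left and right annihilators of a subset $X\subseteq R$ are $l(X)$ and $r(X)$. They are ideals when $X$ is an ideal, and $rl(A)=A$ whenever $A$ is a right annihilator. The homogeneous components of $S$ are ideals. For an ideal $I$, we denote by $\rad(I)$ the intersection of the maximal right ideals containing $I$, so that $\rad(I)/I=J(R/I)$ and $\rad(R)=R$. Other terminology follows \cite{AF, NY}.

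\bigskip

\section{A proof of the CF and FGF conjectures.}

\noindent Let us call a right ideal $A$ a {\it finite annihilator} if $A=r(F)$ for some finite subset $F$ of $R$. A homomorphism from $R_R$ to a free module has only finitely many nonzero coordinates, and each of them is a left multiplication. Hence $R/A$ embeds in a free module if and only if $A$ is a finite annihilator. In particular, $R$ is right CF if and only if all its right ideals are finite annihilators.

\begin{proposition}\label{rigid}
Let $R$ be a ring in which every ideal is a finite annihilator. If $I$ is an ideal such that $ll(I)\subseteq I$, then $ll(I)=I$.
\end{proposition}

\begin{proof}
Since $rl(X)=X$ for every ideal $X$, the map $l$ is injective on ideals. Thus $ll$ is an injective and order preserving map from ideals to ideals. Define ideals $I_\alpha$, for all ordinals $\alpha$, by
$$I_0=I,\qquad I_{\alpha+1}=ll(I_\alpha),\qquad I_\lambda=\bigcap_{\beta<\lambda}I_\beta\quad\text{for $\lambda$ a limit ordinal.}$$
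We have $ll(I_\alpha)\subseteq I_\alpha$ for every $\alpha$, by induction. Indeed, the inclusion holds for $\alpha=0$, it passes to successors on applying $ll$, and at a limit ordinal $\lambda$ we have $ll(I_\lambda)\subseteq ll(I_\beta)\subseteq I_\beta$ for all $\beta<\lambda$. So the chain is descending, and there is a least ordinal $\alpha$ with $I_{\alpha+1}=I_\alpha$. We must show that $\alpha=0$.

If $\alpha=\beta+1$, then $ll(I_{\beta+1})=ll(I_\beta)$. Injectivity gives $I_{\beta+1}=I_\beta$, against the choice of $\alpha$.

Suppose that $\alpha$ is a limit ordinal. The ideals $l(I_\beta)$, $\beta<\alpha$, form an ascending chain, so their union $X$ is an ideal. We have
$$l(X)=\bigcap_{\beta<\alpha}ll(I_\beta)=\bigcap_{\beta<\alpha}I_{\beta+1}=I_\alpha=I_{\alpha+1}=l(l(I_\alpha)),$$
and therefore $X=l(I_\alpha)$. Write $I_\alpha=r(F)$ with $F$ finite. Then $F\subseteq l(I_\alpha)=X$, and so $F\subseteq l(I_\beta)$ for some $\beta<\alpha$. It follows that
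$$I_\beta\subseteq r(F)=I_\alpha\subseteq I_{\beta+1}\subseteq I_\beta.$$
This again contradicts the choice of $\alpha$. Hence $\alpha=0$.
\end{proof}

\noindent We can now prove the CF conjecture. It is the implication $(2)\Rightarrow(3)$ below, since a right CF ring satisfies the standing hypothesis.

\begin{theorem}\label{main}
Let $R$ be a ring in which every right ideal is a right annihilator. Then the following conditions are equivalent:
\begin{enumerate}
\item Every two-sided ideal of $R$ is a finite annihilator.
\item $R$ is right CF.
\item $R$ is right artinian.
\end{enumerate}
When they hold, $l(S)=J$ and every proper left ideal of $R$ has nonzero right annihilator.
\end{theorem}

\begin{proof}
$(3)\Rightarrow(2)$. Let $A=r(X)$ be a right ideal. Choose a finite set $F\subseteq X$ with $r(F)$ minimal. Then $r(F\cup\{x\})=r(F)$ for all $x\in X$, so $A=r(F)$.

$(2)\Rightarrow(1)$ is clear.

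$(1)\Rightarrow(3)$. Note first that $R$ is right Kasch. Indeed, a maximal right ideal $M$ equals $rl(M)$, so there is a nonzero $a\in l(M)$, and $aR\cong R/M$.

For an ideal $I$, define the ideals
$$s(I)=S\cap l(I),\qquad \theta(I)=\rad\big(l(s(I))\big).$$
Thus $s(I)$ is the sum of the minimal right ideals $C$ with $CI=0$, and it is a sum of homogeneous components of $S$. The maps $s$ and $l$ reverse inclusions and $\rad$ preserves them, so $\theta$ preserves inclusions.

Moreover, $\theta$ sends proper ideals to proper ideals. For if $I\neq R$, then $I$ annihilates a simple right module, and this module embeds in $R$. Hence $s(I)\neq0$, so $l(s(I))\neq R$ and $\theta(I)\neq R$.

We say that an ideal $K$ is {\it fixed} if $\theta(K)=K$. The proof is divided into five steps.

\medskip

{\bf Step 1.} We claim that each proper ideal $I$ with $I\subseteq\theta(I)$ lies in a proper fixed ideal, and that there is a least fixed ideal, which is proper.

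\noindent Consider the set of proper ideals $L$ with $I\subseteq L\subseteq\theta(L)$. It contains $I$. As $\theta$ preserves inclusions and properness, this set is closed under unions of nonempty chains and under $\theta$. By Zorn's Lemma it has a maximal element $L$, and then $\theta(L)=L$.

The Knaster--Tarski theorem \cite{Ta2} states that an order preserving map of a complete lattice to itself has a least fixed point. So there is a fixed ideal contained in all the others. It is proper, by the preceding paragraph applied to $I=0$.

\medskip

{\bf Step 2.} We claim that every proper fixed ideal $K$ has the following properties:
\begin{itemize}
\item[(a)] $K=l(s(K))$.
\item[(b)] $R/K$ is a semisimple artinian ring.
\item[(c)] $r(L)\cap s(K)\neq0$ for every proper left ideal $L$ containing $K$.
\end{itemize}

\noindent From $s(K)\subseteq l(K)$ we get
$$ll(K)\subseteq l(s(K))\subseteq\theta(K)=K.$$
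By Proposition~\ref{rigid}, these inclusions are equalities. This proves (a). Taking right annihilators in $ll(K)=l(s(K))$, we also get $l(K)=s(K)\subseteq S$.

Write $K=r(\{a_1,\ldots,a_n\})$. The elements $a_i$ belong to $l(K)$, hence to $S$. So $x+K\mapsto(a_1x,\ldots,a_nx)$ embeds the right module $R/K$ in the semisimple module $S^n$. This proves (b).

Let $L$ be as in (c). By (b), $L/K=(R/K)(1-e)$ for a nonzero idempotent $e$ of $R/K$. By (a), $s(K)$ is a faithful left $R/K$-module. Hence $e\,s(K)$ is nonzero, and it is contained in $r(L)\cap s(K)$.

\medskip

{\bf Step 3.} We claim that the least fixed ideal $K$ satisfies $s(K)=S$ and $K=J$.

\noindent Write $S=s(K)\oplus H$, where $H$ is the sum of the remaining homogeneous components of $S$. Then $H$ is an ideal. So is $I=l(H)$, and $r(I)=H$. Since
$$r(I+K)\cap s(K)\subseteq H\cap s(K)=0,$$
Step 2(c) shows that $I+K=R$. Consequently, no minimal right ideal $C$ satisfies both $CI=0$ and $CK=0$. This means that $s(I)\subseteq H$, and therefore
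$$I=l(H)\subseteq l(s(I))\subseteq\theta(I).$$
If $H\neq0$, then $I$ is proper, and Step 1 gives a proper fixed ideal $K'$ containing $I$. But $K'$ also contains the least fixed ideal $K$, which is impossible because $I+K=R$. Hence $H=0$ and $s(K)=S$.

Now $SK=0$ and $R$ is right Kasch, so $K$ annihilates every simple right module. Thus $K\subseteq J$. The reverse inclusion follows from Step 2(b).

\medskip

By Steps 2 and 3, $R/J$ is semisimple artinian and $l(S)=J$. Every proper left ideal lies in a maximal one, which contains $J$. So Step 2(c) gives
\begin{equation}\label{kasch}
r(L)\cap S\neq0\quad\text{for every proper left ideal $L$ of $R$.}
\end{equation}
In particular, the last assertion of the theorem holds.

\medskip

{\bf Step 4.} We claim that $S$ is finitely generated and essential in $R_R$.

\noindent If $A\subseteq S$ is a right ideal, then $l(A)\supseteq l(S)=J$ and $A=rl(A)$. So $A\mapsto l(A)/J$ is an injective, order reversing map from the submodules of $S_R$ to the left ideals of the semisimple artinian ring $R/J$. Hence $S_R$ has finite length.

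If $A$ is any nonzero right ideal, then $l(A)$ is a proper left ideal. By \eqref{kasch}, $A\cap S=rl(A)\cap S\neq0$.

\medskip

{\bf Step 5.} We claim that $R$ is right artinian.

\noindent For each ideal $I$, the right module $R/I$ embeds in a free module of finite rank. By Step 4, its socle is essential and has finite length. This is known to force $R$ to be right artinian (cf.\ \cite{Bea}), and we include the short argument in our situation.

Put $N=\bigcap_kJ^k$. The modules $(J^k/N)\cap\Soc(R/N)$ have finite length and form a descending chain with zero intersection, so one of them is zero. As the socle is essential, $J^n=N$ for some $n$. Thus $J^n=J^{n+1}$.

Put $L_0=0$ and $L_k=l(J^k)$ for $k\geq1$. Since $R/J$ is semisimple artinian, the socle of a right module consists of the elements annihilated by $J$. Hence $L_{k+1}/L_k=\Soc(R/L_k)$, which has finite length and is essential in $R/L_k$. As $L_{n+1}=L_n$, we conclude that $L_n=R$. Therefore $R_R$ has finite length.
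\end{proof}

\noindent The FGF conjecture now follows by the familiar argument for left Kasch rings (cf.\ \cite[Theorem 7.19]{NY}).

\begin{corollary}\label{FGF}
For any ring $R$, the following conditions are equivalent:
\begin{enumerate}
\item $R$ is QF.
\item $R$ is right FGF.
\item Every right $R$-module generated by two elements embeds in a free module.
\end{enumerate}
\end{corollary}

\begin{proof}
$(1)\Rightarrow(2)$ is classical and $(2)\Rightarrow(3)$ is clear.

$(3)\Rightarrow(1)$. The ring is right CF, so it is right artinian by Theorem~\ref{main}. Let $x\in E(R_R)$ and put $M=R+xR$. Choose a monomorphism $f:M\rightarrow R^n$, and write $f(1)=(a_1,\ldots,a_n)$. The left ideal $\sum Ra_i$ has zero right annihilator, so it equals $R$ by Theorem~\ref{main}. Say $\sum b_ia_i=1$, and define $g:R^n\rightarrow R$ by $g(c_1,\ldots,c_n)=\sum b_ic_i$. Then $g\circ f$ is the identity on $R$, so $R$ is a direct summand of $M$. As $R$ is essential in $M$, we get $x\in R$. Hence $R$ is right self-injective.
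\end{proof}

\noindent The next corollary shows that the additional hypotheses on right CF rings used in \cite{GG1}, \cite{GG2} and \cite[Corollary 3.5]{GSS} always hold. Compare \cite[Corollary 3.8]{GSS}. Recall that $R$ is right extending if each right ideal is essential in a direct summand of $R_R$.

\begin{corollary}
Let $R$ be a right CF ring. Then $Z(R_R)=J$, the ring $R$ is right extending, and every cyclic right $R$-module embeds essentially in a projective module.
\end{corollary}

\begin{proof}
Since $S$ is essential, $Z(R_R)=l(S)=J$. Let $A$ be a right ideal. As $R$ is semiperfect, $l(A)=Re\oplus U$ for an idempotent $e$ and a left ideal $U\subseteq J$. Then
$$A=rl(A)=(1-e)R\cap r(U)\supseteq(1-e)R\cap S,$$
so $A$ is essential in $(1-e)R$.

It follows that $R_R$ is a finite direct sum of uniform modules. Embed a given cyclic module in a direct sum of uniform projective modules, with as few summands as possible. The image meets each summand nontrivially, since otherwise that summand could be dropped. So the embedding is essential.
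\end{proof}

\noindent The following examples mark the limits of these results.

\begin{example}
Faith and Menal \cite{FM} constructed a right noetherian ring in which every right ideal is a right annihilator and which is not right artinian. So the word ``finite'' cannot be omitted from Theorem~\ref{main}(1). Bj\"ork's example \cite{B1} is a right CF ring which is not QF. So two generators cannot be replaced by one in Corollary~\ref{FGF}.
\end{example}

\begin{example}
Let $k$ be a field with an endomorphism $\sigma$ such that $[k:\sigma(k)]$ is infinite. Let $V$ be the bimodule $k$, with the usual left action and with the right action given by $\sigma$. The only ideals of the trivial extension $R=k\ltimes V$ are $0=r(1)$, $R=r(0)$ and $V=r(v)$, where $0\neq v\in V$. But $R$ is not right artinian. So condition (1) of Theorem~\ref{main} does not suffice without the hypothesis on right ideals.
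\end{example}

\bigskip

\section{The socle of tight rings.}

\noindent Right CF rings are right Kasch and generalized right $R$-tight. Conjecture 2 of \cite{GSS} predicts that these two properties already give a finitely generated essential right socle. The ideals of such a ring need not be finite annihilators, as any right PF ring which is not right artinian shows by Theorem~\ref{main}. So Proposition~\ref{rigid} is not available, and we keep a hypothesis on the radical.

For a subset $F$ of a ring, let $F^m$ be the set of products of $m$ elements of $F$. An ideal is {\it locally nilpotent} if each of its nonempty finite subsets $F$ satisfies $F^m=\{0\}$ for some $m$. By K\"onig's Lemma, right T-nilpotent ideals are locally nilpotent. In line with \cite{GSS}, we say that the Jacobson radical of a ring is {\it completely nil} (resp., {\it completely locally nilpotent}) if every factor ring has nil (resp., locally nilpotent) Jacobson radical.

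We impose these conditions on $R/l(S)$. As $Z(R_R)\subseteq l(S)$, they follow from the same conditions on $R/Z(R_R)$. Hence the next theorem contains \cite[Theorems 2.5 and 3.4]{GSS}. Its first step adapts Osofsky's counting argument \cite{O}, as used in \cite{GSS}. Its second step needs neither the idempotents of a cogenerator ring nor T-nilpotence.

\begin{theorem}\label{tight}
Let $R$ be a right Kasch ring satisfying one of the following conditions:
\begin{enumerate}
\item $R$ is right $R$-tight and the Jacobson radical of $R/l(S)$ is completely nil.
\item $R$ is generalized right $R$-tight and the Jacobson radical of $R/l(S)$ is completely locally nilpotent.
\end{enumerate}
Then $S$ is finitely generated and essential in $R_R$.
\end{theorem}

\begin{proof}
Tightness is used only through the following fact.
\begin{itemize}
\item[$(*)$] If $A$ and $B$ are right ideals with $A\cap B=0$, then there is a finite set $F\subseteq l(B)$ with $r(F)\cap A=0$. In case (1), $F$ may be taken to have one element.
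\end{itemize}
Indeed, the projection $A\oplus B\rightarrow A$ extends to a homomorphism $R\rightarrow E(R_R)$. Its image is cyclic, so it embeds in some $R^n$, with $n=1$ in case (1). Take for $F$ the set of coordinates of the image of $1$ in $R^n$.

Let $\{H_i\}_{i\in\Omega}$ be the homogeneous components of $S$, and put $H_X=\bigoplus_{i\in X}H_i$ for $X\subseteq\Omega$. Since $R$ is right Kasch, there are exactly $|\Omega|$ isomorphism classes of simple right modules. For $a\in R$, put
$$\supp(a)=\{i\in\Omega\mid aH_i\neq0\}.$$
Then $\supp(a+b)\subseteq\supp(a)\cup\supp(b)$. Also $\supp(ab)\subseteq\supp(a)\cap\supp(b)$, because each $H_i$ is an ideal.

We will twice use the following observation: if $T$ is a simple right module with $Ta\neq0$ and $Tb\neq0$, then $TaRb=Tb\neq0$.

\medskip

{\bf Step 1.} We claim that $\Omega$ is finite.

\noindent Suppose not. By Tarski's Lemma \cite{Ta1}, there are an infinite cardinal $\kappa$ and a family $\mathcal K$ of subsets of $\Omega$ such that $|\mathcal K|>|\Omega|$, each member of $\mathcal K$ has cardinality $\kappa$, and distinct members meet in fewer than $\kappa$ elements. The set
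$$N=\{a\in R\mid |\supp(a)|<\kappa\}$$
is an ideal containing $l(S)$.

Fix $X\in\mathcal K$, and let $F$ be given by $(*)$ for $A=H_X$ and $B=H_{\Omega\setminus X}$. The elements of $F$ have support in $X$. For each nonzero $x\in H_X$ there is a $y\in F$ with $0\neq yx\in H_X$. By induction, $r(F^m)\cap H_X=0$ for all $m\geq1$. So $X$ is the union of the supports of the finitely many elements of $F^m$, and hence $F^m\not\subseteq N$ for all $m$.

In both cases (1) and (2) this gives $F\not\subseteq\rad(N)$. Thus there are an element $y_X\in F$ and a simple right module $T_X$ such that $T_XN=0$ and $T_Xy_X\neq0$.

If $X\neq Y$ belong to $\mathcal K$, then the elements of $y_XRy_Y$ have support in $X\cap Y$, so $y_XRy_Y\subseteq N$. By the observation above, $T_X\not\cong T_Y$. We have found more than $|\Omega|$ pairwise nonisomorphic simple right modules, a contradiction.

\medskip

Let $P$ be the set of those $a\in R$ for which $aL$ is finitely generated and semisimple for some essential right ideal $L$. This set is an ideal. Indeed, suppose that $L$ and $L'$ are such right ideals for $a$ and $b$, and let $c\in R$. Then $(a+b)(L\cap L')\subseteq aL+bL'$, the module $caL$ is an image of $aL$, and $ac$ maps the essential right ideal $\{x\in R\mid cx\in L\}$ into $aL$.

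\medskip

{\bf Step 2.} We claim that, for each $i\in\Omega$, there is a $y_i\in P$ with $\supp(y_i)=\{i\}$ which is not nilpotent modulo $l(S)$.

\noindent Put $H=H_i$, and choose a right ideal $W$ such that $S\oplus W$ is essential in $R_R$. Given a maximal submodule $M$ of $H_R$, write $H=M\oplus C$ and apply $(*)$ to $A=C$ and $B=M\oplus H_{\Omega\setminus\{i\}}\oplus W$. We obtain an element $y_M$ with $y_MB=0$ and $y_MC\neq0$. Then $y_M(S\oplus W)=y_MH$ is simple, so $y_M\in P$ and $\supp(y_M)=\{i\}$. Moreover,
\begin{equation}\label{inside}
0\neq y_MH\subseteq U\quad\text{for every ideal $U\subseteq H$ with $U\not\subseteq M$},
\end{equation}
because $H=U+M$ gives $y_MH=y_MU$.

We show next that $H$ contains a minimal nonzero ideal. If it did not, transfinite recursion would give a limit ordinal $\lambda$ and a strictly descending chain $\{U_\alpha\}_{\alpha<\lambda}$ of nonzero ideals contained in $H$, with zero intersection. Choose minimal right ideals $C_\alpha\subseteq U_\alpha$ with $C_\alpha\cap U_{\alpha+1}=0$. Their sum is direct, and they are all isomorphic to $C_0$. As $H_R$ is semisimple, there is a homomorphism $f:H\rightarrow C_0$ which is nonzero on every $C_\alpha$. The maximal submodule $M=\Ker f$ then contains no $U_\alpha$. By \eqref{inside}, $0\neq y_MH\subseteq\bigcap_{\alpha<\lambda}U_\alpha=0$, which is absurd.

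So let $U\subseteq H$ be a minimal nonzero ideal, and choose a maximal submodule $M$ of $H_R$ not containing $U$. By \eqref{inside} and minimality, the ideal $Ry_MH$ equals $U$. Hence $ay_MH\not\subseteq M$ for some $a\in R$. Put $y_i=ay_M\in P$. Then $\supp(y_i)=\{i\}$, $y_iM=0$ and $H=y_iH+M$. Therefore $y_i^2H=y_iH$, and $y_i^mH=y_iH\neq0$ for all $m\geq1$.

\medskip

{\bf Step 3.} We claim that $P=R$.

\noindent In both cases the Jacobson radical of $R/l(S)$ is nil, so $y_i\notin\rad(l(S))$. Choose simple right modules $T_i$ with $T_i\,l(S)=0$ and $T_iy_i\neq0$. For $i\neq j$ the elements of $y_iRy_j$ have empty support, that is, they lie in $l(S)$. Hence $T_i\not\cong T_j$. Since $\Omega$ is finite, the $T_i$ represent all the simple right modules. So $P$ annihilates no simple right module, and $P=R$.

\medskip

As $1\in P$, some essential right ideal is finitely generated and semisimple. This right ideal must be $S$.
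\end{proof}

\noindent We end with a variant of \cite[Theorem 2.6]{GSS} for generalized right $R$-tight rings.

\begin{corollary}
For any ring $R$, the following conditions are equivalent:
\begin{enumerate}
\item $R$ is right PF.
\item $R_R$ is a cogenerator, $R$ is generalized right $R$-tight, and the Jacobson radical of $R/l(S)$ is completely locally nilpotent.
\end{enumerate}
\end{corollary}

\begin{proof}
$(1)\Rightarrow(2)$. Here $E(R_R)=R$, and $R/Z(R_R)$ is von Neumann regular because $R$ is right self-injective. So all the factor rings of $R/l(S)$ have zero Jacobson radical.

$(2)\Rightarrow(1)$. By Theorem~\ref{tight}, there are only finitely many simple right modules $C_1,\ldots,C_n$ up to isomorphism. We conclude as in \cite{O, GSS}. Since $R_R$ is a cogenerator, each $E(C_i)$ is isomorphic to a direct summand of $R_R$. Being projective with a local endomorphism ring, it is the projective cover of a simple module. The $n$ simple modules so obtained are pairwise nonisomorphic, so every simple right module has a projective cover among the $E(C_i)$. Hence $R$ is semiperfect \cite[Theorem 27.6]{AF}, and $R_R$ is a finite direct sum of copies of the $E(C_i)$. Thus $R$ is right self-injective.
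\end{proof}

\bigskip

\end{document}
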